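\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Small-time global exact controllability of the primitive equations with a stress-free or no-slip bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
{\it We prove that the three-dimensional primitive equations of the ocean, with temperature and Coriolis force, can be steered from any $H^1$ state exactly onto any Lipschitz trajectory in any positive time. For a stress-free bottom, the controls are supported in an arbitrary open set. For a no-slip bottom, they are supported in an arbitrarily thin neighborhood of the lateral sides of the periodic cell, and nothing acts on the rest of the bottom. The pressure is treated as an unknown source independent of the vertical variable. The no-slip condition is overcome by steady streaming in a superposition of stable Stokes layers.}
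\end{abstract}

\section{Control Problem.}

We study two control problems for the primitive equations:
\begin{itemize}
\item[(i)] for a stress-free bottom: steering the flow from an arbitrary open set;
\item[(ii)] for a no-slip bottom: steering the flow from the lateral sides.
\end{itemize}
In both problems the initial state may be large and the time may be short.

Let $\T^2=\R^2/\mathbb Z^2$, $\Omega=\T^2\times(0,1)$ and $x=(x',z)$. A prime on a differential operator refers to $x'$. We write $\bar v=\int_0^1v\,dz$ and $v^\perp=(-v_2,v_1)$, and $\|\cdot\|$, $(\cdot,\cdot)$ refer to $L^2(\Omega)$. The state $U=(v,\theta)$ consists of the horizontal velocity and the temperature. The vertical velocity is $w(v)=-\int_0^z\dv' v\,dz'$. With a Coriolis parameter $c\in\R$, put
$$
B(U,U_1)=v\cdot\nabla'U_1+w(v)\p_zU_1,\qquad
\CC U=\Big(cv^\perp-\nabla'\!\int_0^z\theta\,dz',\,0\Big),
$$
and $\GG(U)=B(U,U)+\CC U$. The primitive equations read
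\begin{equation}\label{pe}
\p_tU-\Delta U+\GG(U)+(\nabla'p(t,x'),0)=h,\qquad \dv'\bar v=0 .
\end{equation}
We impose $\p_z\theta=0$ at $z=0,1$ and $\p_zv=0$ at $z=1$, and one of the conditions
$$
\mbox{(S)}\quad \p_zv=0\ \mbox{ at }z=0,\qquad\qquad \mbox{(D)}\quad v=0\ \mbox{ at }z=0 .
$$
Given an open set $\omega\subset\Omega$, a \emph{control} is a function $h\in L^2((0,T)\times\Omega;\R^3)$ that vanishes for $x\notin\omega$.

Let $H=\{U\in L^2(\Omega;\R^3):\dv'\bar v=0\}$. The orthogonal projection onto $H$ is $\PP U=(v-Q\bar v,\theta)$, where $Q=\nabla'(\Delta')^{-1}\dv'$. Let $V=H\cap H^1$, with the additional condition $v|_{z=0}=0$ in case (D). Let $A$ be the self-adjoint operator in $H$ defined by the form $(\nabla U,\nabla U_1)$ on $V$. Its domain consists of the $H^2$ functions in $H$ that satisfy the boundary conditions, and $A=-\PP\Delta$; see \cite{HK} for (D). The eigenfunctions of $A$ are smooth on $\overline\Omega$, by separation of variables. Thus \eqref{pe} becomes
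\begin{equation}\label{abs}
\p_tU+AU+\PP\GG(U)=\PP h .
\end{equation}
A \emph{strong solution} belongs to
$$
X=H^1(0,T;H)\cap L^2(0,T;D(A))\cap C([0,T];V).
$$
We use the same letter for other time intervals. A \emph{weak solution} is a weakly continuous $U\in L^\infty(0,T;H)\cap L^2(0,T;V)$ that satisfies \eqref{abs} against smooth $V$-valued test functions, together with the energy inequality from $t=0$. Galerkin's method gives a global weak solution for every $U(0)\in H$ and every control \cite{LTW}. A \emph{trajectory} is a strong solution $\widehat U$ with $h=0$ and $\nabla\widehat U\in L^\infty((0,T)\times\Omega)$. Smooth solutions, in particular states of rest, are trajectories.

\medskip\noindent
{\bf Global exact controllability problem:}
{\it Given $T>0$, $U_0\in V$ and a trajectory $\widehat U$, find a control such that $U(0)=U_0$ and $U(T)=\widehat U(T)$.}

\begin{theorem}\label{t1}
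Assume {\rm (S)}, and let $\omega\subset\Omega$ be any non-empty open set. For every $T>0$, every $U_0\in V$ and every trajectory $\widehat U$, there are a control and a strong solution of \eqref{abs} with $U(0)=U_0$ and $U(T)=\widehat U(T)$.
\end{theorem}

For the no-slip bottom we use the following condition.

\medskip\noindent
{\bf Condition 1.} {\it There is a closed square $\KK\subset(-\frac12,\frac12)^2$ such that $\omega\supset(\T^2\setminus\KK)\times(0,1)$.}

\medskip
The square may fill almost the whole cell, so this is a problem of control through the lateral boundary.

\begin{theorem}\label{t2}
Assume {\rm (D)} and Condition 1. For every $T>0$, every $U_0\in V$ and every trajectory $\widehat U$, there are a control and a weak solution of \eqref{abs} with $U(0)=U_0$ and $U(T)=\widehat U(T)$. This solution is strong near $t=T$.
\end{theorem}

The proof of Theorem \ref{t2} accepts any weak solution on the initial time interval. In particular it applies to the strong solution whenever that exists globally. We do not settle case (D) for an arbitrary $\omega$.

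The mathematical theory of \eqref{pe} was begun by Lions, Temam and Wang \cite{LTW}. For global regularity see \cite{CT,KZ,HK}; we do not use it. The closest controllability result known to us is that of Boulvard, Gao and Nersesyan \cite{BGN}. They obtain approximate controllability by a heat source made of finitely many Fourier modes, which therefore acts in the whole domain. Optimal control was studied in \cite{No}, and a linear quasi-geostrophic model in \cite{FGO}. We know of no global result for \eqref{pe} with localized controls, not even an approximate one.

For the Navier--Stokes and Boussinesq systems, local exact controllability is proved in \cite{Im,FGIP,FI2}. Small-time global results based on Coron's return method \cite{Co} hold without boundary \cite{CF,FI2}, and with slip conditions when the control meets every boundary component \cite{CMS}. The no-slip case is the problem of J.-L.~Lions. For a rectangle controlled from its lateral sides, it is solved in \cite{CMSZ} with the help of a small additional force distributed in the interior. Theorem \ref{t1} requires no contact of $\omega$ with the boundary, and Theorem \ref{t2} requires no additional force. The primitive equations have a further difficulty: the term $w\p_zU$ is nonlocal and loses a derivative, and the inviscid system is ill-posed around some shear flows \cite{Re}.

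Our starting point is the paper of Imanuvilov and Yamamoto \cite{IY}; see also \cite{BK,IKY}. There a source independent of $x_n$ is determined by differentiating in $x_n$ and using a Carleman weight that decreases quadratically in $x_n$. The pressure in \eqref{pe} is a source of this kind. We remove it by taking differences in $z$, and we use such a weight to carry information along vertical lines. The other Carleman tools come from \cite{FI,IY03,FL}. The global part of Theorem \ref{t1} combines Coron's potential flows with saturation and relaxation arguments in the spirit of \cite{AS,GHM}. Theorem \ref{t2} uses the steady streaming of Rayleigh and Schlichting \cite{Ri} to imitate a moving bottom. We spread the oscillation over many dyadic frequencies. Their streaming velocities add up, while the quantity that governs stability, through Hardy's inequality, stays small.

Sections 2 and 3 contain the proofs of Theorems \ref{t1} and \ref{t2}, respectively.

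\section{Proof of Theorem \ref{t1}.}

The last stage of the control, in both theorems, is provided by the following lemma.

\begin{lemma}\label{local}
Let the assumptions of Theorem \ref{t1} or of Theorem \ref{t2} hold. If $\|U_0-\widehat U(0)\|_{H^1}$ is small enough, there are a control and a strong solution with $U(0)=U_0$ and $U(T)=\widehat U(T)$.
\end{lemma}

Let $N_U(x')$ be the $L^2(0,1)$-norm of $(|U|+|\nabla U|)(x',\cdot)$, and put $n(U)=\|U\|_{H^1}^{1/2}\|U\|_{H^2}^{1/2}$. We have $|v|+|w(v)|\le CN_U$, and $\|N_U\|_{L^4(\T^2)}\le Cn(U)$ by Ladyzhenskaya's inequality. Hence
\begin{equation}\label{bil}
\|B(U,U_1)(x',\cdot)\|_{L^2(0,1)}\le CN_UN_{U_1},\qquad \|B(U,U_1)\|\le Cn(U)n(U_1).
\end{equation}
Note that $\|n(U)\|_{L^4(0,T)}\le\|U\|_X$.

For a smooth function $\psi(x)$ and parameters $s,\lambda,M\ge1$, $\mu\ge0$, set
$$
\sigma=\frac{s}{t^2(T-t)^2},\qquad \alpha=\sigma(e^{\lambda\psi}-M),\qquad \tau=\lambda\sigma e^{\lambda\psi},\qquad P_\mu=\p_t-\Delta+\mu .
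$$
Then $|\sigma'|\le C\sigma^{3/2}$ and $|\sigma''|\le C\sigma^2$, uniformly in $s$.

\begin{lemma}\label{carl} {\bf (Carleman estimates).}
Let $E$ be a compact subset of $\T^2$ or $\R^3$ on which $\nabla\psi\neq0$. There are $\lambda_0$ and $C$ such that the following statements hold for $\lambda\ge\lambda_0$, $M\ge1+\sup e^{\lambda\psi}$, $s\ge s_0(\lambda,M)$ and all $\mu\ge0$. All functions in them are square integrable and vanish for $x\notin E$.

{\rm (a)} If $P_\mu u\in L^2_{loc}$ and $k\in\{0,-1\}$, then
$$
\lambda\iint\tau^{2k}e^{2\alpha}\big(\tau^3u^2+\tau|\nabla u|^2+\tau\mu u^2\big)\le C\iint\tau^{2k}e^{2\alpha}|P_\mu u|^2 .
$$

{\rm (b)} On $\T^2$, if $P_\mu u=F_0+\dv F$, then
$$
\lambda\iint e^{2\alpha}\big(\tau u^2+\tau^{-1}\mu u^2\big)\le C\iint e^{2\alpha}\big(\tau^{-2}F_0^2+|F|^2\big).
$$

{\rm (c)} On $\T^2$, for each $t$ and each vector field $y\in H^1$, with $|Dy|^2=|\dv y|^2+|\curl y|^2$,
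$$
\lambda\int e^{2\alpha}(|y|^2+|\nabla y|^2)\le C\int\tau e^{2\alpha}|Dy|^2,\qquad
\lambda\int e^{2\alpha}|y|^2\le C\int\tau^{-1}e^{2\alpha}|Dy|^2 .
$$
\end{lemma}

\noindent{\bf Proof.}
Put $\gamma=\alpha+k\log\tau$ and $\tilde\tau=\tau+k\lambda$. Then $\nabla\gamma=\tilde\tau\nabla\psi$, and the Hessian is $\gamma''=\lambda\tau\nabla\psi\otimes\nabla\psi+\tilde\tau\psi''$. We take $s_0$ so large that $\tau\ge2\lambda$ and that the terms of size $C(\lambda,M)\sigma^{5/2}$ below are at most $\tau^3$.

(a) Since $\alpha\le-\sigma$, cutting off in time and mollifying reduces the claim to smooth $u$ with compact support. For $y=e^\gamma u$ we have $e^\gamma P_\mu u=Sy+Jy$, where
$$
S=-\Delta+\mu-|\nabla\gamma|^2-\gamma_t,\qquad J=\p_t+2\nabla\gamma\cdot\nabla+\Delta\gamma .
$$
Integration by parts gives
\begin{align*}
2\iint Sy\,Jy&=\iint4\gamma''(\nabla y,\nabla y)+\big(4\gamma''(\nabla\gamma,\nabla\gamma)+4\nabla\gamma\cdot\nabla\gamma_t+\gamma_{tt}-\Delta^2\gamma\big)y^2\\
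&\ge4\lambda\iint\tau\tilde\tau^2|\nabla\psi|^4y^2-C\iint(\tau|\nabla y|^2+\tau^3y^2).
\end{align*}
Multiplying $Sy$ by $\lambda\tau|\nabla\psi|^2y$, we get
$$
\lambda\iint\tau|\nabla\psi|^2(|\nabla y|^2+\mu y^2)\le\lambda\iint\tau\tilde\tau^2|\nabla\psi|^4y^2+\iint|Sy|^2+C\iint\tau^3y^2 .
$$
We combine the two inequalities and take $\lambda$ large.

(b) We may assume that $u,F_0,F$ vanish near $t=0$. Solve $(P_\mu+L\tau^2)u_1=F_0+\dv F$ on $\T^2$ with $u_1(0)=0$, where $L$ is large in terms of $\max|\nabla\psi|$ only. Testing with $e^{2\alpha}u_1$ gives
$$
\iint e^{2\alpha}(\tau^2u_1^2+|\nabla u_1|^2+\mu u_1^2)\le C\iint e^{2\alpha}(\tau^{-2}F_0^2+|F|^2).
$$
Let $\chi$ be a cut-off function equal to $1$ near $E$ and supported where $\nabla\psi\ne0$. Then $P_\mu(u-\chi u_1)=L\tau^2\chi u_1+2\nabla\chi\cdot\nabla u_1+u_1\Delta\chi$. Apply (a) with $k=-1$ to $u-\chi u_1$, and use $\lambda\le\tau$ for $\chi u_1$.

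(c) Identify $y$ with $y_1+iy_2$, so that $|Dy|=|(\p_1-i\p_2)y|$. The operator $Z=e^\gamma(\p_1-i\p_2)e^{-\gamma}$ satisfies $[Z^*,Z]=2\Delta\gamma\ge C^{-1}\lambda\tau$ on $E$. Hence $\lambda\int\tau e^{2\gamma}|y|^2\le C\int e^{2\gamma}|Dy|^2$. Use this with $k=\pm\frac12$, together with $\int e^{2\alpha}|\nabla y|^2\le C\int e^{2\alpha}(|Dy|^2+\tau^2|y|^2)$. The latter follows from $\int|\nabla(e^\alpha y)|^2=\int|D(e^\alpha y)|^2$. $\blacksquare$

\begin{lemma}\label{obs}
Let $\omega$ be as in Lemma \ref{local} and let $K>0$. There are $C,s_1>0$ with the following property. Suppose that $\Phi\in X$ satisfies $\p_t\Phi+A\Phi=\PP F$, and that, with $N=|\Phi|+|\nabla\Phi|$ and some $f,g\in L^2$,
\begin{equation}\label{str}
|F-g|\le|f|+KN,\qquad|\p_zg|\le KN,\qquad|\bar g|\le K\bar N .
\end{equation}
Then, with $\rho=\exp(s_1t^{-2}(T-t)^{-2})$,
\begin{equation}\label{obsin}
\int_0^T\rho^{-8}\|\Phi\|^2dt\le C\int_0^T\rho^{-6}\big(\|f\|^2+\|\Phi\|^2_{L^2(\omega)}\big)dt .
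\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Write $\Phi=(\phi,\vartheta)$, so that $\p_t\Phi-\Delta\Phi+(\nabla'p,0)=F$. By \eqref{str},
\begin{equation}\label{colF}
\int_0^1|F|^2dz\le C\int_0^1(|f|^2+N^2)dz .
\end{equation}
Choose a small disc $D$ with center $x_0'$ and an interval $I$ such that $D\times I\subset\omega$. In case (D) we take $I=(0,1)$. Fix $L$ such that $\{L|x'-x_0'|^2\le3\}\subset D$, and put $D_0=\{L|x'-x_0'|^2<\frac12\}$ and $\Omega_0=D_0\times(0,1)$. No constant below depends on $s$.

\emph{Step 1: horizontal propagation.}
Let $\psi(x')\ge0$ be a smooth function on $\T^2$ with all its critical points in $D_0$ (move the critical points of a Morse function). Let $\chi(x')$ vanish near these points, with $1-\chi\in C_c^\infty(D_0)$. Put $d=\dv'\phi$ and $r=\curl'\phi$.

Consider the form $\int_0^1|e'|^2dz$ on the functions $e\in H^1(0,1)$ with $\bar e=0$, and also $e(0)=0$ in case (D). Let $e_j$ be its orthonormal eigenfunctions and $\mu_j$ its eigenvalues. For almost all $(t,x')$, the function $d(t,x',\cdot)$ lies in this form domain. So $d_j=\int_0^1de_j\,dz$ satisfies $\sum d_j^2=\int_0^1d^2dz$ and $\sum\mu_jd_j^2=\int_0^1|\p_zd|^2dz$.

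Multiply the equation for $\phi$ by $e_j$ and integrate in $z$. The pressure drops out, since it is independent of $z$ and $\bar e_j=0$. Taking $\dv'$, we get $P_{\mu_j}d_j=\dv'F_j$, where $F_j$ is the $j$-th coefficient of the velocity part of $F$. Therefore
$$
P_{\mu_j}(\chi d_j)=\dv'(\chi F_j-2d_j\nabla'\chi)-\nabla'\chi\cdot F_j+d_j\Delta'\chi .
$$
The same holds for $r$, with the eigenfunctions obtained without the condition $\bar e=0$. In that case the curl removes the pressure. Lemma \ref{carl}(b) and summation over $j$ give
$$
\lambda\iint e^{2\alpha}\chi^2\big(\tau(d^2+r^2)+\tau^{-1}(|\p_zd|^2+|\p_zr|^2)\big)\le C\iint e^{2\alpha}\big(|F|^2+1_{\Omega_0}N^2\big).
$$
Apply the first inequality of Lemma \ref{carl}(c) to $\chi\phi$, and the second to $\chi\p_z\phi$. Apply Lemma \ref{carl}(a), with $k=0$, to the cosine coefficients of $\chi\vartheta$. Altogether,
$$
\lambda\iint e^{2\alpha}N^2\le C\iint e^{2\alpha}|F|^2+C(\lambda)\iint1_{\Omega_0}\sigma e^{2\alpha}N^2 .
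$$
The weight is independent of $z$. So \eqref{colF} lets us absorb $N$ by fixing a large $\lambda$, independent of $M$. With $a=1+\max e^{\lambda\psi}$ we obtain, for $M\ge a$ and large $s$,
\begin{equation}\label{hor}
\int_0^Te^{-2M\sigma}\|\Phi\|_{H^1}^2dt\le C\int_0^Te^{-2(M-a)\sigma}\big(\|f\|^2+\|\Phi\|^2_{H^1(\Omega_0)}\big)dt .
\end{equation}

\emph{Step 2: vertical propagation.}
We claim that there is $b\ge a$ such that, for $M\ge b+1$ and large $s$,
\begin{equation}\label{ver}
\int_0^Te^{-2(M-a)\sigma}\|\Phi\|^2_{H^1(\Omega_0)}dt\le C\mathcal R,
\end{equation}
where
$$
\mathcal R=\int_0^T\Big(e^{-2(M+1)\sigma}\|\Phi\|_{H^1}^2+e^{-2(M-b)\sigma}\big(\|f\|^2+\|\Phi\|^2_{H^1(D\times I)}\big)\Big)dt .
$$
In case (D) this is obvious. In case (S), extend $\Phi,F,f,g$ to $z\in\R$ by even reflections. This preserves the equation, the regularity and the first two inequalities in \eqref{str}.

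Fix $z_0\in I$ and $k\in C_c^\infty(I)$ with $\int k=1$. Write $\langle\Phi\rangle=\int k\Phi\,dz$ and $\Psi=\Phi-\langle\Phi\rangle$. The pressure cancels in this difference:
$$
(\p_t-\Delta)\Psi=F-\langle F\rangle-\int k''\Phi\,dz .
$$
By \eqref{str},
\begin{equation}\label{dif}
|(\p_t-\Delta)\Psi|\le C\Big(|f|+N+\Big|\int_{z_0}^zN\,dz'\Big|+\int_I(|f|+N)\,dz'\Big).
\end{equation}

We use Lemma \ref{carl}(a) in $\R^3$ with
$$
\psi_1=3-L|x'-x_0'|^2-(z-z_0)^2,\qquad \alpha_1=\sigma\big(e^{\lambda_1\psi_1}-e^{3\lambda_1/2}-M+a\big).
$$
Here $\lambda_1$ is large and $e^{3\lambda_1/2}-e^{\lambda_1}\ge a+1$. Put $b=a+e^{3\lambda_1}$. Then $\alpha_1\le-(M-b)\sigma$ everywhere, $\alpha_1\le-(M+1)\sigma$ where $\psi_1\le1$, and $\alpha_1\ge-(M-a)\sigma$ in $\Omega_0$.

Let $\chi_1$ be supported in $\mathcal S=\{\psi_1>0\}$ and vanish near $(x_0',z_0)$. Let it equal $1$ on $\{\psi_1\ge1\}$, except in a small ball contained in $D\times I$. The weight $\alpha_1$ decreases as $|z-z_0|$ grows, so
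$$
\int_{\mathcal S}e^{2\alpha_1}\Big|\int_{z_0}^zN\,dz'\Big|^2dx\le C\int_{\mathcal S}e^{2\alpha_1}N^2dx .
$$
The weighted terms that contain $f$, an integral over $I$ or a derivative of $\chi_1$ are bounded by $C\mathcal R$. So is the contribution of $N$ from the part of $\mathcal S$ where $\chi_1\neq1$. Lemma \ref{carl}(a) for $\chi_1\Psi$, together with \eqref{dif}, now yields
$$
\int_0^T\!\!\int_{\mathcal S}e^{2\alpha_1}N^2\le\frac Cs\int_0^T\!\!\int_{\mathcal S}e^{2\alpha_1}N^2+C\mathcal R .
$$
This proves \eqref{ver}.

\emph{Step 3: conclusion.}
Take $M=4(2b+1)$. In $\mathcal R$ we use the interpolation inequality
$$
\|\Phi\|^2_{H^1(D\times I)}\le Ce^{-2(b+1)\sigma}\|\Phi\|_{H^2}^2+Ce^{2(b+1)\sigma}\|\Phi\|^2_{L^2(\omega)} .
$$
Maximal $L^2$-regularity for $e^{-(M+1)\sigma}\Phi$ and \eqref{colF} give
$$
\int_0^Te^{-2(M+1)\sigma}\|\Phi\|^2_{H^2}dt\le C\int_0^Te^{-2(M+1)\sigma}\big(\sigma^3\|\Phi\|_{H^1}^2+\|f\|^2\big)dt .
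$$
For large $s$, the term with $\|\Phi\|_{H^1}$ is absorbed by the left side of \eqref{hor}. We obtain \eqref{obsin} with $\rho=e^{(2b+1)\sigma}$. $\blacksquare$

\medskip\noindent{\bf Proof of Lemma \ref{local}.}
Let $\Lambda R=B(\widehat U,R)+B(R,\widehat U)+\CC R$. For $R$ and $\Phi=(\phi,\vartheta)$ in $V$ we have $(\Lambda R,\Phi)=(R,\Lambda^*\Phi)$, where
$$
\Lambda^*\Phi=-B(\widehat U,\Phi)-(c\phi^\perp,0)+(g_1,g_2,w(\phi)),
$$
and $g_1,g_2$ are defined by
$$
\p_zg_j=\p_j\widehat U\cdot\p_z\Phi-\p_z\widehat U\cdot\p_j\Phi,\qquad \bar g_j=\overline{\p_j\widehat U\cdot\Phi}.
$$
Indeed, for smooth $\widehat U$, integration by parts gives $g_j=\p_j\widehat U\cdot\Phi-\p_j(q-\bar q)$ with $q=\int_0^z\p_z\widehat U\cdot\Phi\,dz'$. The Lipschitz case follows by approximation.

Both $\Lambda$ and $\Lambda^*$ are bounded from $V$ to $L^2$, uniformly in $t$. Hence the forward problem for $\mathcal L=\p_t+A+\PP\Lambda$ and the backward problem for $\mathcal L^*=-\p_t+A+\PP\Lambda^*$ are well posed in $X$. After reversal of time, Lemma \ref{obs} applies to every $\Phi\in X$, with $f=\mathcal L^*\Phi$ and $F=f-\Lambda^*\Phi$.

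Let $\rho^4\tilde f\in L^2$. By \eqref{obsin} and the Riesz theorem, there are $Y\in L^2(0,T;H)$ and a control $h$, both linear in $\tilde f$, such that
$$
\int_0^T(\tilde f+h,\Phi)\,dt=\int_0^T(Y,\mathcal L^*\Phi)\,dt\quad\mbox{for all }\Phi\in X,
$$
and $\|\rho^3Y\|_{L^2}+\|\rho^3h\|_{L^2}\le C\|\rho^4\tilde f\|_{L^2}$. Thus $Y$ is the strong solution of $\mathcal LY=\PP(\tilde f+h)$ with $Y(0)=0$. Put $\rho_*(t)=\rho(\max(t,T/2))$. The equation for $\rho_*^2Y$ gives $\|\rho_*^2Y\|_X\le C\|\rho^4\tilde f\|_{L^2}$.

Now let $R_0\in V$ and $\rho_*^4f\in L^2$. Solve $\mathcal LR_1=\PP(1_{t<T/2}f)$ with $R_1(0)=R_0$. Let $\chi(t)$ equal $1$ on $[0,T/2]$ and $0$ near $T$, and take $\tilde f=1_{t>T/2}f-\chi'R_1$. Then $R=\chi R_1+Y$ depends linearly on $(R_0,f)$ and satisfies
$$
\mathcal LR=\PP(f+h),\qquad R(0)=R_0,\qquad\|\rho_*^2R\|_X\le C\big(\|R_0\|_{H^1}+\|\rho_*^4f\|_{L^2}\big).
$$
By \eqref{bil}, $\|\rho_*^4B(R,\tilde R)\|_{L^2}\le C\|\rho_*^2R\|_X\|\rho_*^2\tilde R\|_X$. For small $R_0=U_0-\widehat U(0)$, the contraction principle therefore gives a solution with $f=-B(R,R)$. Then $U=\widehat U+R$ solves \eqref{abs}, and $R(T)=0$. $\blacksquare$

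\medskip
The next lemma also holds under the assumptions of either theorem.

\begin{lemma}\label{pert}
Let $0<t_*<T$.

{\rm (a)} Let $n(U^*)\in L^4(0,t_*)$. Suppose that $n(E_j)\to0$ in $L^4(0,t_*)$, $r_j\to0$ in $L^2((0,t_*)\times\Omega)$, and $R_j^0\to0$ in $V$. Then, for large $j$, the problem
$$
\p_tR+AR+\PP\big(\GG(U^*+E_j+R)-\GG(U^*)\big)=\PP r_j,\qquad R(0)=R_j^0,
$$
has a solution $R_j\in X$, and $R_j\to0$ in $X$.

{\rm (b)} For $U_0,U_1\in V$, there are strong solutions of \eqref{abs}, with forces $F\in C_c^\infty((0,t_*)\times\Omega)$ in place of $h$, that start at $U_0$ and end arbitrarily near $U_1$ in $V$.

{\rm (c)} Suppose that controlled solutions starting at $U_0$ reach, at times $t_j\to t_*$, states that converge in $V$ to $\widehat U(t_*)$. Then one of them has a strong controlled continuation with $U(T)=\widehat U(T)$.
\end{lemma}

\noindent{\bf Proof.}
(a) By \eqref{bil}, the linearization of $\GG$ at $U^*$ has small norm from $X$ to $L^2$ on short subintervals. So the linearized problem is well posed in $X$, and the claim follows from \eqref{bil} by contraction.

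(b) Take any path in $X$ from $U_0$ to $U_1$. Approximate in $L^2$ the force that produces it, and use (a).

(c) Fix $t^*\in(t_*,T)$ and set $h=0$ on $(t_j,t^*)$. The equation is autonomous. By (a), the states at time $t^*$ converge to $\widehat U(t^*)$ in $V$. Apply Lemma \ref{local} on $(t^*,T)$. $\blacksquare$

\medskip
In the rest of this section we assume (S). Write $U_0\to_tU_1$ if strong controlled solutions starting at $U_0$ reach, at times $t_j\to t$, states that converge to $U_1$ in $V$. This relation is closed with respect to $U_1$. By Lemma \ref{pert}(a), $U_0\to_tU_1$ and $U_1\to_{t'}U_2$ imply $U_0\to_{t+t'}U_2$.

\begin{lemma}\label{jump}
For all $U_0\in V$ and $Y\in C_c^\infty(\Omega;\R^3)$, we have $U_0\to_0U_0+\PP Y$.
\end{lemma}

\noindent{\bf Proof.}
Let $D\times I\subset\omega$ and $k$ be as in the proof of Lemma \ref{obs}, and put $\beta(z)=z-\int_0^zk$. Call $\varphi\in C^\infty(\T^2)$ \emph{admissible} if $\Delta'\varphi\in C_c^\infty(D)$. For such $\varphi$, choose $\varphi_1\in C_c^\infty(D;\R^2)$ with $\dv'\varphi_1=-\Delta'\varphi$. Then $W=(\nabla'\varphi+k(z)\varphi_1,0)$ belongs to $D(A)$, and its vertical velocity is $-\beta\Delta'\varphi$. Set
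$$
Z=(\nabla'\varphi,-\beta\Delta'\varphi),\qquad L_\varphi U=Z\cdot\nabla U+(\varphi''v,0),\qquad\Gamma_\varphi=(c(\nabla'\varphi)^\perp,0).
$$
Up to terms supported in $\omega$, the fields $W$, $\Delta W$ and $B(W,W)$ are $z$-independent gradients. Up to such terms we also have $\CC W=\Gamma_\varphi$ and $B(W,U)+B(U,W)=L_\varphi U$.

Let $Y\in C_c^\infty(\omega)$ and $a_\eps(t)=\eps^{-1}a(t/\eps)$, where $0\le a\in C_c^\infty(0,1)$ and $\int a=1$. It follows that $U+a_\eps W$ is a controlled solution on $(0,\eps)$, with the same end points as $U$, whenever $U\in X$ solves
\begin{equation}\label{aux}
\p_tU+AU+\PP\GG(U)+a_\eps\PP(L_\varphi U+\Gamma_\varphi-Y)=0 .
\end{equation}

\emph{Step 1: the limit $\eps\to0$.}
The field $Z$ is tangent to $\p\Omega$. Its flow $\Xi_r$ has a horizontal component $\Xi_r'$ that is independent of $z$. Put
$$
\Xi_r^*U=\big((D\Xi'_r)^Tv\circ\Xi_r,\ \theta\circ\Xi_r\big).
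$$
Then $\p_r\Xi_r^*U=L_\varphi\Xi_r^*U$. Both $\Xi_r^*$ and $L_\varphi$ preserve the $z$-independent gradients. Hence $\PP\Xi^*_{-r}$ is the group generated by $-\PP L_\varphi$. It is bounded on $V$, and it preserves smoothness and the boundary conditions. Let $\mathcal T_{\varphi,Y}$ be the time-one map of the affine equation
\begin{equation}\label{aff}
\p_rU+\PP(L_\varphi U+\Gamma_\varphi-Y)=0 .
\end{equation}
We show that $U_0\to_0\mathcal T_{\varphi,Y}U_0$.

Choose a smooth $U_0'\in D(A)$ near $U_0$. Let $U^1(t)$ be the solution of \eqref{aff} with initial value $U_0'$, evaluated at $r=\int_0^ta_\eps$. Then $U^1+R$ solves \eqref{aux} if
$$
\p_tR+AR+a_\eps\PP L_\varphi R=r_1,\qquad r_1=-AU^1-\PP\GG(U^1+R).
$$
In case (S) we have $A=-\Delta$. Since $Z$ is tangent to $\p\Omega$, integration by parts gives $|(L_\varphi R,R+AR)|\le C_\varphi\|R\|_{H^1}^2$. As $\int a_\eps=1$, Gronwall's lemma yields
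$$
\|R\|_{L^\infty(0,\eps;H^1)}+\|R\|_{L^2(0,\eps;H^2)}\le C_\varphi\big(\|R(0)\|_{H^1}+\|r_1\|_{L^2((0,\eps)\times\Omega)}\big),
$$
uniformly in $\eps\le1$. The function $U^1$ is bounded in $H^2$. By \eqref{bil}, if $\|U_0-U_0'\|_{H^1}$ and $\eps$ are small, a contraction gives a solution with $R(0)=U_0-U_0'$ and
$$
\limsup_{\eps\to0}\|R(\eps)\|_{H^1}\le2C_\varphi\|U_0-U_0'\|_{H^1}.
$$
Letting $U_0'\to U_0$ proves the claim.

\emph{Step 2: transport of jumps.}
Let $\mathcal Y$ be the set of all $Y\in C_c^\infty(\Omega;\R^3)$ for which the lemma holds for every $U_0$. It is closed under addition. It contains $C_c^\infty(\omega)$, by Step 1 with $\varphi=0$. Moreover $\mathcal T_{-\varphi,0}=\mathcal T_{\varphi,0}^{-1}$, and so
$$
\mathcal T_{-\varphi,0}\big(\mathcal T_{\varphi,0}U_0+\PP Y\big)=U_0+\PP\Xi_1^*Y .
$$
Thus $\mathcal Y$ is invariant under every $\Xi_1^*$. By a partition of unity, it remains to show that each point of $\Omega$ is carried into $\omega$ by a composition of the flows $\Xi_1$.

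At each $x'$, the vectors $\nabla'\varphi(x')$ span $\R^2$. Otherwise, for some $e\ne0$ and the Green function $G$ of $\T^2$, the function $e\cdot\nabla'G(x'-\cdot)$ would be constant in $D$. Being harmonic away from $x'$, it would be constant on $\T^2\setminus\{x'\}$, which contradicts its singularity. So the orbits of the horizontal flows are open, and there is only one orbit. We can therefore move any point of $\Omega$ to $\{x_0'\}\times(0,1)$.

Finally take $\varphi\in C_c^\infty(D)$ equal to $-|x'-x_0'|^2/4$ near $x_0'$. On that vertical segment the flow is $\dot z=\beta(z)$. Here $\beta=z>0$ below the support of $k$, and $\beta=z-1<0$ above it. Hence the point enters $\omega$ in finite time, which we make equal to $1$ by rescaling $\varphi$. $\blacksquare$

\medskip\noindent{\bf Proof of Theorem \ref{t1}.}
Let $t_*=T/2$. By Lemma \ref{pert}(b) and (c), it suffices to prove $U_0\to_{t_*}U^*(t_*)$, where $U^*$ is a strong solution starting at $U_0$ with a force $F\in C_c^\infty((0,t_*)\times\Omega)$.

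Put $Y(t)=\int_0^tF$, and let $Y_j(t)=Y(it_*/j)$ for $it_*/j\le t<(i+1)t_*/j$. Then $E_j=\PP(Y_j-Y)\to0$ in $L^\infty(0,t_*;D(A))$. Let $R_j$ be given by Lemma \ref{pert}(a) with $r_j=-AE_j$ and $R_j^0=0$. Between the nodes $it_*/j$, the function $U^*+E_j+R_j$ solves \eqref{abs} with $h=0$. At the nodes it has jumps of the kind considered in Lemma \ref{jump}. Hence
$$
U_0\to_{t_*}U^*(t_*)+E_j(t_*-0)+R_j(t_*).
$$
Letting $j\to\infty$ completes the proof. $\blacksquare$

\section{Proof of Theorem \ref{t2}.}

We assume (D) and Condition 1, and we fix $t_*=T/2$. A horizontal vector field $u$ is identified with $(u,0)$. Write $\mathcal E(U)=\p_tU-\Delta U+\GG(U)$. A term is called \emph{removable} if it is the sum of a gradient $\nabla'q(t,x')$ and a control. In particular, a smooth field $u(t,x')$ that is curl-free near $\KK$ is removable. Fix $\kappa\in C_c^\infty([0,1))$ with $\kappa(0)=1$ and $\int\kappa=0$.

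We first solve the problem for a bottom that is allowed to slide with a velocity of a special form.

\begin{lemma}\label{slide}
Let $\delta_0>0$. There are smooth fields $u(t,x')$, $\eta(t,x')$, $\ell(t,x)$, vanishing near $t=0$ and $t=t_*$, and a function $U^*\in\ell+X$ on $(0,t_*)$, such that:

{\rm (a)} $\dv'u=0$ on $\T^2$, while $\curl'u=0$ and $u\cdot\nabla'u=\eta$ near $\KK$;

{\rm (b)} $\ell$ is horizontal, $\dv'\bar\ell=0$, $\p_z\ell=0$ at $z=1$, and $\ell=-\eta$ at $z=0$;

{\rm (c)} $\mathcal E(U^*)$ is removable, $U^*(0)=U_0$, and $\|U^*(t_*)-\widehat U(t_*)\|_{H^1}<\delta_0$.
\end{lemma}

\noindent{\bf Proof.}
By Lemma \ref{pert}(b), there is a strong solution $U^\circ$ from $U_0$ to a state near $\widehat U(t_*)$. Its force $F$ is smooth and is supported in a time interval $[t_1,t_2]\subset(0,t_*)$. Let $\chi(x_1)$ be smooth and periodic, with mean $1$, and vanish near $\KK$. Let $d(t)$ be smooth, equal to $0$ for $t\le t_1$ and to $1$ for $t\ge t_2$, with $d'>0$ in between.

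For integers $j\to\infty$, the forces $F_j=\chi(x_1+jd(t))F$ converge to $F$ weakly-$*$ in $L^\infty(0,t_*;L^2)$. Let $\p_tE_j+AE_j=\PP(F_j-F)$ with $E_j(0)=0$. Then $E_j$ is bounded in $X$ and in $L^\infty(0,t_*;D((1+A)^{3/4}))$. By compactness, $E_j\to0$ in $C([0,t_*];V)$, and so $n(E_j)\to0$ in $L^4$. For a fixed large $j$, Lemma \ref{pert}(a) gives a strong solution $\tilde U$ with force $F_j$ that starts at $U_0$ and ends near $\widehat U(t_*)$.

Let $e_1$ be the first coordinate vector, $m=jd'$, and
$$
U^m(t,x)=\tilde U(t,x-jd(t)e_1)+m(t)e_1 .
$$
This function has the same end points as $\tilde U$, because $j$ is an integer. By Galilean invariance, $\mathcal E(U^m)$ equals
$$
\chi(x_1)F(t,x-jde_1)+m'e_1+cme_1^\perp
$$
up to a gradient. So it is removable.

Let $\xi$ be a smooth divergence-free field on $\T^2$ equal to $(-x_1,x_2)$ near $\KK$. Let $\varrho\in C_c^\infty(0,t_*)$ equal $1$ on $[t_1,t_2]$. For large $M$, set
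$$
u=M\varrho e_1+M^{-1}m\xi,\qquad\eta=-me_1+M^{-2}m^2\,\xi\cdot\nabla'\xi,
$$
$$
E=-M^{-2}m^2\kappa(z)\,\xi\cdot\nabla'\xi,\qquad\ell=me_1+E .
$$
Then (a) and (b) hold. As $M\to\infty$, $E$ tends to $0$ with all its derivatives. Apply Lemma \ref{pert}(a) around $U^m$, with right side $-(\p_t-\Delta)E$. For large $M$ it gives a small $R\in X$ such that $U^*=U^m+E+R$ satisfies (c). $\blacksquare$

\medskip
We fix these objects and imitate the sliding bottom by oscillations. For an integer $J\geq 1$, define
$$
b(s,\zeta)=\frac2{\sqrt J}\sum_{j=1}^J2^j\,\mathrm{Re}\big[e^{i4^js}(1-q_j(\zeta))\big],\qquad q_j(\zeta)=\exp(-2^je^{i\pi/4}\zeta).
$$
Let $b_\infty(s)=b(s,\infty)$ and $b_0=b-b_\infty$, and let $b_1$ be a periodic primitive of $b_\infty$. Then $b(s,0)=0$ and $(\p_s-\p_\zeta^2)b_0=0$. Moreover,
\begin{equation}\label{lac}
\zeta^2|\p_\zeta b|\le\frac2{\sqrt J}\sum_{j=1}^J(2^j\zeta)^2e^{-2^j\zeta/\sqrt2}\le\frac{C_0}{\sqrt J},
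\end{equation}
with an absolute constant $C_0$. We fix $J$ so that $C_0\|u\|_{L^\infty}/\sqrt J\le1/32$.

The mean of $b^2-b_\infty^2$ over a period in $s$ is
$$
\Pi(\zeta)=\frac2J\sum_{j=1}^J4^j\big(|q_j|^2-2\,\mathrm{Re}\,q_j\big).
$$
We have $\int_0^\infty\zeta|q_j|^2d\zeta=4^{-j}/2$ and $\int_0^\infty\zeta q_j\,d\zeta=-i4^{-j}$. Hence
\begin{equation}\label{stream}
\int_0^\infty\zeta\,\Pi(\zeta)\,d\zeta=1\qquad\mbox{for every }J .
\end{equation}
Consequently there are functions $g$ and $g_1$, periodic in $s$, such that
\begin{align*}
(\p_s-\p_\zeta^2)g&=b_\infty^2-b^2,& g(s,0)&=1,\\
(\p_s-\p_\zeta^2)g_1&=-b_0,& \p_\zeta g_1(s,0)&=0 .
\end{align*}
Indeed, the mean of $g$ is $\int_\zeta^\infty(\zeta'-\zeta)\Pi(\zeta')d\zeta'$, which equals $1$ at $\zeta=0$ by \eqref{stream}. The function $b_0$ has mean zero. Each of the finitely many non-zero Fourier modes solves an ordinary differential equation on the half-line, with zero boundary data and a decaying solution. The functions $b_0,g,g_1$ and their derivatives are $O(e^{-\zeta})$, even after multiplication by powers of $\zeta$.

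Let $\delta>0$ be small. Finite sums of eigenfunctions of $A$ with smooth time coefficients are dense in $X$. So we can choose a smooth $U^\sharp=(v^\sharp,\theta^\sharp)\in\ell+X$ with
\begin{equation}\label{sharp}
\|U^\sharp-U^*\|_X+\|\mathcal E(U^\sharp)-\mathcal E(U^*)\|_{L^2((0,t_*)\times\Omega)}\le\delta .
\end{equation}
From now on, constants $C$ are independent of $\delta$ and $\eps$, while the constants in $O(\cdot)$ may depend on $\delta$.

Put $s=t/\eps^2$, $\zeta=z/\eps$, $G(s)=\int_0^{1/\eps}g\,d\zeta$ and $LU=u\cdot\nabla'U+(v\cdot\nabla'u,0)$. Define
\begin{align}
U_\eps&=U^\sharp+\eps^{-1}b_\infty u+\Theta+\Lambda,\label{app}\\
\Theta&=-\eps b_1\PP LU^\sharp-\eps G\,Q\eta+\tfrac12\eps^2b_1^2(\PP L)^2U^\sharp,\nonumber\\
\Lambda&=\big(\eps^{-1}b_0u+g\eta-\kappa(\zeta)\Theta_v|_{z=0},\ \ \eps g_1\,u\cdot\nabla'\theta^\sharp\big).\nonumber
\end{align}
The subscripts $v$ and $\theta$ denote the velocity and temperature parts. The velocity $v_\eps$ of $U_\eps$ vanishes at $z=0$, because $v^\sharp=-\eta$ and $g=1$ there. Also $\dv'\bar v_\eps=0$, because $\dv'u=0$, $\int_0^1g\,dz=\eps G$ and $\int\kappa=0$. Thus $U_\eps$ is smooth and $V$-valued. It equals $U^\sharp$ near $t=0$ and $t=t_*$.

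\begin{lemma}\label{res}
There are a control $h$ and a functional $r$ such that, for all $\Psi\in V$,
$$
(\p_tU_\eps+\GG(U_\eps),\Psi)+(\nabla U_\eps,\nabla\Psi)=(h,\Psi)+\langle r,\Psi\rangle,
$$
and $\|r\|_{L^2(0,t_*;V')}\le\delta+O(\eps^{1/2})$.
\end{lemma}

\noindent{\bf Proof.}
Since $\dv'u=0$, we have $w(v_\eps)=O(z)$ and $w(v_\eps)=w(v^\sharp)+O(\eps)$. We first list the terms of $\mathcal E(U_\eps)$ that do not decay in $\zeta$, according to their order.
\begin{itemize}
\item Orders $\eps^{-3}$ and $\eps^{-2}$: the terms $b_\infty'u$ and $b_\infty^2u\cdot\nabla'u$. They are removable by Lemma \ref{slide}(a).
\item Order $\eps^{-1}$: the terms
$$
b_\infty(\p_tu-\Delta'u+cu^\perp)+b_\infty(1-\PP)LU^\sharp-G'Q\eta .
$$
The first is curl-free near $\KK$, and the other two are gradients.
\item Order $1$: the terms
$$
\mathcal E(U^\sharp)-b_\infty b_1(1-\PP)L\PP LU^\sharp-b_\infty G\,L(Q\eta).
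$$
The first is removable up to an error of norm at most $\delta$, by \eqref{sharp}. The second is a gradient. The third is removable, since $L(\nabla'q)=\nabla'(u\cdot\nabla'q)$ near $\KK$.
\item The remaining such terms are $O(\eps)$.
\end{itemize}

Next we list the terms that decay in $\zeta$. In the velocity equation they are
$$
\eps^{-3}(\p_s-\p_\zeta^2)b_0\,u+\eps^{-2}\big[(\p_s-\p_\zeta^2)g\,\eta+(b^2-b_\infty^2)u\cdot\nabla'u\big]+O(\eps^{-1}e^{-\zeta}).
$$
Here we used $w(v_\eps)\p_z\Lambda_v=O(\eps^{-1}e^{-\zeta})$. The first term is zero. The bracket vanishes near $\KK$, so it is a control. The last term is $O(\eps^{1/2})$ in $V'$, by Hardy's inequality $\|\Psi_v/z\|\le2\|\p_z\Psi_v\|$. In the temperature equation the decaying terms are
$$
\eps^{-1}\big[(\p_s-\p_\zeta^2)g_1+b_0\big]u\cdot\nabla'\theta^\sharp+O(e^{-\zeta}).
$$
The bracket is zero, and the rest is $O(\eps^{1/2})$ in $L^2$.

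Finally, the Neumann conditions hold for $U_\eps$ up to $O(\eps)$. This contributes $O(\eps)$ to $r$. $\blacksquare$

\medskip\noindent{\bf Proof of Theorem \ref{t2}.}
Let $U$ be any weak solution on $(0,t_*)$ with $U(0)=U_0$ and the control of Lemma \ref{res}. Put $R=U-U_\eps$. We combine the energy inequality for $U$, the equation for $U$ tested with $U_\eps$, and Lemma \ref{res}. This gives
\begin{equation}\label{rel}
\frac12\|R(t)\|^2+\int_0^t\|\nabla R\|^2\le\frac12\|R(0)\|^2-\int_0^t\Big[(B(R,U_\eps)+\CC R,R)+\langle r,R\rangle\Big].
\end{equation}
We estimate $(B(R,U_\eps),R)$ term by term according to \eqref{app}, taking $\eps\le\eps_0(\delta)$.

By \eqref{bil} and Ladyzhenskaya's inequality,
$$
|(B(R,U^\sharp),R)|\le Cn(U^\sharp)\|R\|_{H^1}^{3/2}\|R\|^{1/2},
$$
and $\int_0^{t_*}n(U^\sharp)^4dt\le C$. The term with $\Theta$ is $O(\eps)\|R\|_{H^1}^2$.

For $\Lambda$ we use the Hardy inequalities
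$$
\|R_v/z\|\le2\|\nabla R\|,\qquad\|w(R_v)/z\|\le2\sqrt2\,\|\nabla R\| .
$$
We have $z^2|\nabla'\Lambda_v|+|\nabla'\Lambda_\theta|+z|\p_z\Lambda_\theta|=O(\eps)$. By \eqref{lac} and the choice of $J$, we also have $z^2|\p_z\Lambda_v|\le\frac1{32}+O(\eps)$. Hence
$$
|(B(R,\Lambda),R)|\le\tfrac14\|\nabla R\|^2+O(\eps)\|R\|^2_{H^1}.
$$

There remains the term $\eps^{-1}b_\infty(\mathcal AR,R)$, where $\mathcal AR=\frac12(\nabla'u+(\nabla'u)^T)R_v$. It is large but oscillatory, and we integrate it by parts in time. Let $S=(1+\eps^2A)^{-1}$. Since $\|R-SR\|\le\eps\|\nabla R\|$,
$$
\eps^{-1}\big|(\mathcal AR,R)-(\mathcal ASR,SR)\big|\le C\|R\|\,\|\nabla R\| .
$$
By \eqref{bil}, $\p_tR\in L^1(0,t_*;D(A)')$, so $SR$ is absolutely continuous in $H$. With $\Psi=S\PP\mathcal ASR$ we obtain
$$
\eps^{-1}b_\infty(\mathcal ASR,SR)=\frac d{dt}\big[\eps b_1(\mathcal ASR,SR)\big]-\eps b_1(\mathcal A_tSR,SR)-2\eps b_1\langle\p_tR,\Psi\rangle .
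$$
The first two expressions that carry the factor $\eps b_1$ are bounded by $C\eps\|R\|^2$. For the third, the spectral theorem and Agmon's inequality on $\T^2$ give
$$
\|\Psi\|+\eps\|\Psi\|_{H^1}+\eps^2\|\Psi\|_{H^2}+\eps\|\Psi\|_{L^\infty(\T^2;L^2(0,1))}\le C\|R\| .
$$
Moreover,
$$
|v_\eps|+|w(v_\eps)|+|\nabla'U_\eps|+z|\p_zU_\eps|\le C\eps^{-1}.
$$
With Hardy's inequality this gives $\|B(U_\eps,R)\|+\|B(R,U_\eps)\|\le C\eps^{-1}\|R\|_{H^1}$. The equation for $R$ reads
$$
\langle\p_tR,\Psi\rangle=-(\nabla R,\nabla\Psi)-\big(B(R,R)+B(U_\eps,R)+B(R,U_\eps)+\CC R,\Psi\big)-\langle r,\Psi\rangle .
$$
Using the first inequality of \eqref{bil} for $B(R,R)$, we conclude that
$$
\eps|\langle\p_tR,\Psi\rangle|\le C\|R\|\big(\|R\|_{H^1}+\|R\|_{H^1}^2+\|r\|_{V'}\big).
$$

We insert these estimates in \eqref{rel} and use Young's inequality. By \eqref{sharp} and Lemma \ref{res}, for $\eps\le\eps_0(\delta)$,
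$$
\|R(t)\|^2+\int_0^t\|R\|^2_{H^1}\le C\delta^2+C\int_0^t\Big[\big(1+n(U^\sharp)^4\big)\|R\|^2+\|R\|\,\|R\|_{H^1}^2\Big].
$$
The right side is continuous in $t$. As long as it is small, the cubic term is absorbed by the left side, and Gronwall's lemma bounds both sides by $C\delta^2$. For small $\delta$, a continuity argument extends this to the whole interval. Thus
$$
\int_0^{t_*}\|R\|^2_{H^1}dt\le C\delta^2 .
$$

Hence there is a time $t_\delta\in(t_*-\delta,t_*)$ with $\|R(t_\delta)\|^2_{H^1}\le C\delta$. For small $\delta$ we have $U_\eps(t_\delta)=U^\sharp(t_\delta)$. So $U(t_\delta)\to U^*(t_*)$ in $V$ as $\delta\to0$. The number $\delta_0$ in Lemma \ref{slide} was arbitrary, and therefore the hypothesis of Lemma \ref{pert}(c) is satisfied. That lemma gives a strong controlled continuation with $U(T)=\widehat U(T)$. $\blacksquare$

\begin{thebibliography}{99}
\small
\bibitem{AS} A. Agrachev and A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, J. Math. Fluid Mech. 7 (2005), 108--152.
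\bibitem{BGN} P.-M. Boulvard, P. Gao and V. Nersesyan, Controllability and ergodicity of 3D primitive equations driven by a finite-dimensional force, arXiv:2010.05976.
\bibitem{BK} A. Bukhgeim and M. Klibanov, Global uniqueness of a class of multidimensional inverse problems, Soviet Math. Dokl. 24 (1981), 244--247.
\bibitem{CT} C. Cao and E. Titi, Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics, Ann. of Math. 166 (2007), 245--267.
\bibitem{Co} J.-M. Coron, On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions, ESAIM: COCV 1 (1996), 35--75.
\bibitem{CF} J.-M. Coron and A. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, Russian J. Math. Phys. 4 (1996), 429--448.
\bibitem{CMS} J.-M. Coron, F. Marbach and F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, J. Eur. Math. Soc. 22 (2020), 1625--1673.
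\bibitem{CMSZ} J.-M. Coron, F. Marbach, F. Sueur and P. Zhang, Controllability of the Navier--Stokes equation in a rectangle with a little help of a distributed phantom force, Ann. PDE 5 (2019).
\bibitem{FL} C. Fabre and G. Lebeau, Prolongement unique des solutions de l'\'equation de Stokes, Comm. Partial Differential Equations 21 (1996), 573--596.
\bibitem{FGO} E. Fern\'andez-Cara, G. Garcia and A. Osses, Insensitizing controls for a large-scale ocean circulation model, C. R. Acad. Sci. Paris 337 (2003), 265--270.
\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O. Imanuvilov and J.-P. Puel, Local exact controllability of the Navier--Stokes system, J. Math. Pures Appl. 83 (2004), 1501--1542.
\bibitem{FI} A. Fursikov and O. Imanuvilov, Controllability of Evolution Equations, Seoul National University, 1996.
\bibitem{FI2} A. Fursikov and O. Imanuvilov, Exact controllability of the Navier--Stokes and Boussinesq equations, Russian Math. Surveys 54 (1999), 565--618.
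\bibitem{GHM} N. Glatt-Holtz, D. Herzog and J. Mattingly, Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations, Ann. PDE 4 (2018).
\bibitem{HK} M. Hieber and T. Kashiwabara, Global strong well-posedness of the three dimensional primitive equations in $L^p$-spaces, Arch. Ration. Mech. Anal. 221 (2016), 1077--1115.
\bibitem{Im} O. Imanuvilov, Remarks on exact controllability for the Navier--Stokes equations, ESAIM: COCV 6 (2001), 39--72.
\bibitem{IKY} O. Imanuvilov, Y. Kian and M. Yamamoto, Inverse parabolic problems of determining functions with one spatial-component independence by Carleman estimate, arXiv:2009.09710.
\bibitem{IY03} O. Imanuvilov and M. Yamamoto, Carleman inequalities for parabolic equations in Sobolev spaces of negative order and exact controllability for semilinear parabolic equations, Publ. RIMS 39 (2003), 227--274.
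\bibitem{IY} O. Imanuvilov and M. Yamamoto, Determination of source terms and coefficients dependent on $n-1$ spatial variable of parabolic and Schr\"odinger equations, arXiv preprint, November 2023.
\bibitem{KZ} I. Kukavica and M. Ziane, On the regularity of the primitive equations of the ocean, Nonlinearity 20 (2007), 2739--2753.
\bibitem{LTW} J.-L. Lions, R. Temam and S. Wang, On the equations of the large-scale ocean, Nonlinearity 5 (1992), 1007--1053.
\bibitem{No} M. Nodet, Optimal control of the primitive equations of the ocean with Lagrangian observations, ESAIM: COCV 16 (2010), 400--419.
\bibitem{Re} M. Renardy, Ill-posedness of the hydrostatic Euler and Navier--Stokes equations, Arch. Ration. Mech. Anal. 194 (2009), 877--886.
\bibitem{Ri} N. Riley, Steady streaming, Annu. Rev. Fluid Mech. 33 (2001), 43--65.
\end{thebibliography}

\end{document}
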